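# Character sheaves on graded Lie algebras: classification and Hecke relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all character sheaves on an arbitrary cyclically graded reductive Lie algebra, in terms of bi-orbital sheaves on Levi subalgebras and simple modules over extended cyclotomic Hecke algebras. Every Hecke relation is computed by a matrix $b$-function, with no condition on its zeros, and comes from a cuspidal relation in rank one. The multiplicity of each root is one plus a difference of ranks of Lusztig–Yun blocks. The arguments are uniform in the type and the grading.

## 1. Introduction

Let $G$ be a connected complex reductive group, $\theta$ an automorphism with $\theta^m=1$, and $\mathfrak g=\bigoplus_{i\in\mathbb Z/m}\mathfrak g_i$ the resulting grading. Fix a group $K$ with $(G^\theta)^\circ\subset K\subset G^\theta$. Put $V=\mathfrak g_1$ and $V^*=\mathfrak g_{-1}$, with nilpotent cones $\mathcal N$ and $\mathcal N^*$.

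Call a $K$-equivariant complex on $V$ *admissible* if its singular support lies in $V\times\mathcal N^*$. A *character sheaf* is a simple admissible perverse sheaf. Equivalently, it is the Fourier transform of a simple equivariant perverse sheaf on $\mathcal N^*$. It is *bi-orbital* if it is supported on $\mathcal N$. It is *cuspidal* if no shift of it is a summand of a proper parabolic induction. The basic problem is to determine the supports and local systems of the character sheaves.

### Previous results

Lusztig solved the problem for $m=1$ [Lu]. For classical symmetric pairs it was solved case by case; see [VX1] and the references in [LTVX]. Inner gradings of $SL_n$ and classical gradings of type II are studied in [X1]. For general gradings the known explicit results concern cuspidal or full-support sheaves.

- Grinberg, Vilonen and Xue [GVX, VX2] obtained Hecke algebras from nearby cycles for stable gradings. Related Hecke algebras occur in [BNS], under stability and simplicity hypotheses.
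- Vilonen and Xue [VX3] treated unstable classical gradings of type I. They read Hecke relations from scalar $b$-functions whose zeros lie in a half-open interval of length one.
- Liu, Tsai, Vilonen and Xue [LTVX] showed that cuspidal character sheaves correspond to simple modules over the endomorphism algebras of certain nearby cycle sheaves. The gradings that occur are classified in [LVX].
- Xue [X2] computed the Hecke algebras case by case for stable exceptional gradings. The unstable ones are left open there.

Lusztig and Yun [LY] decomposed the category into blocks. Liu [Liu] parametrised their simple objects by modules over degenerate double affine Hecke algebras. That parametrisation does not describe the local systems of the character sheaves.

### New results

Let $M$ be the centraliser in $G$ of a semisimple element of $V$. Put
$$\mathfrak z=\mathfrak z_M=Z(\mathfrak m)\cap V,\qquad V_M=[\mathfrak m,\mathfrak m]\cap V,\qquad K_M=K\cap M .$$
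A *datum* is a pair $(M,C)$, where $C$ is a bi-orbital $K_M$-equivariant character sheaf on $V_M$. Its *rank* is $\dim\mathfrak z$. Let $W$ be the stabiliser of the isomorphism class of $C$ in the finite group $N_K(M)/K_M$.

A *wall* is the kernel of a nonzero weight of $\mathfrak z$ on $\mathfrak g$. The group $W$ acts freely on the complement $\mathfrak z^\circ$ of the walls. Put $B=\pi_1(\mathfrak z^\circ/W)$. The sheaf $C$ determines a 2-cocycle $\kappa$ on $W$, and hence a twisted group algebra $\mathbb C_\kappa[B]$. Each finite-dimensional $\mathbb C_\kappa[B]$-module $L$ gives an intermediate extension $\mathrm{IC}(L)$ supported on $K(\mathfrak z+\operatorname{supp}C)$; see §3.

For a wall $H$, let $e_H\ge1$ be the order of its pointwise stabiliser in $W$. Let $T_H\in\mathbb C_\kappa[B]$ lift a meridian around $H$. Put $M_H=Z_G(H)$. Then $(M,C)$ is also a datum of rank one for $(K_{M_H},V_{M_H})$. We call it the *datum at $H$*.

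**Theorem A (classification).**

1. For every wall $H$ there is a monic polynomial $P_H$ of degree $e_H$, with $P_H(0)\neq0$, such that $\mathrm{IC}(L)$ is admissible if and only if $P_H(T_H)L=0$ for all $H$. The polynomial depends only on the datum at $H$ and the scaling of $T_H$.
2. Put $\mathcal H(M,C)=\mathbb C_\kappa[B]/(P_H(T_H))_H$. Then $L\mapsto \mathrm{IC}(L)$ is a bijection
$$\bigsqcup_{(M,C)/K}\operatorname{Irr}\mathcal H(M,C)\ \xrightarrow{\ \sim\ }\ \{\text{character sheaves on }V\}/\cong .$$
3. The algebra $\mathcal H(M,C)$ has dimension $|W|$. It is a crossed product of a cyclotomic Hecke algebra of a normal reflection subgroup $W'\subset W$ with the group $W/W'$.

In particular every datum occurs. The bi-orbital sheaves are the summands of parabolic inductions of cuspidal bi-orbital sheaves (see the proof of Lemma 6), and the latter are classified in [LVX].

Call a datum *cuspidal* if $C$ is cuspidal and $Z(\mathfrak m)\cap\mathfrak g_0$ is central in $\mathfrak g$. By [LTVX], these are exactly the data of the cuspidal character sheaves. So Theorem A includes the cuspidal sheaves of unstable exceptional gradings and of spin groups.

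The remaining results concern the polynomial $P$, of degree $e$, attached to a datum of rank one. Proposition 4 computes $P$ from a matrix $b$-function. In the scalar case it gives the Hecke relation without the hypothesis on zeros in [VX3, Theorem 4.3].

**Theorem B (reduction to cuspidal relations).**

1. Let $\nu$ be a cocharacter of $K_M$, and let $C_0$ be a simple summand, up to shift, of the parabolic restriction $\operatorname{Res}_\nu C$. Then $(M^\nu,C_0)$ is a datum of rank one for $G^\nu$. Let $P_0$ be its polynomial and $e_0$ its degree, with $P_0=x-1$ if $\mathfrak z$ is central in $\mathfrak g^\nu$. After rescaling the variables,
$$P(x^{e_0})=P_0(x^{e}).$$
One can choose $\nu$ so that $(M^\nu,C_0)$ is cuspidal.
2. If $m=2$, then after rescaling $P$ is $x-1$, $x^2-1$ or $(x-1)^2$. Thus for every symmetric pair the algebras in Theorem A are extended Iwahori–Hecke algebras with parameters $\pm1$.

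For a character sheaf $F$, let $r(F)$ be the Krull dimension of $\operatorname{Ext}^*_{K^\circ}(F,F)$ over $H^*(BK^\circ)$. For $C$ we use $K_M^\circ$. This number is the rank of the Lusztig–Yun block, that is, the dimension of the connected centre of the reductive group indexing the block (§7.2).

**Theorem C (multiplicities).** For a datum $(M,C)$ of rank one,
$$P(x)=\prod_A\,(x-u_A)^{\,1+r(A)-r(C)} .$$
Here $A$ runs over the character sheaves with datum $(M,C)$, and $u_A$ is the scalar by which the meridian acts. In particular $\sum_A(1+r(A)-r(C))=e$.

We do not compute the cocycle on $W/W'$. Nor do we tabulate the roots for the cuspidal rank one gradings not covered by [VX2, VX3, X1, X2].

**Sources of ideas.** The shape of Theorem A follows Howlett–Lehrer theory and its analogue for Cherednik algebras [LS]. The extension across codimension two in §5.2 adapts an idea of Losev [Lo]. Relations between roots of $b$-functions, weights and ranks go back to Gyoja [Gy] for prehomogeneous vector spaces; for weights see also [LoY]. Applying hyperbolic localisation along spirals to nearby cycles comes from [LTVX].

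## 2. A finiteness criterion

We identify perverse sheaves with regular holonomic algebraic $\mathcal D$-modules, and the latter with their global sections. Everything below applies equally with $V\cap[\mathfrak g,\mathfrak g]$ in place of $V$, and therefore to the pairs $(K_M,V_M)$. We use Vinberg's basic results [Vi] freely: Jordan decomposition, conjugacy of Cartan subspaces, and finiteness of the number of nilpotent orbits.

Put $R=\mathbb C[V]^K$, and let $\pi:V\to Q=\operatorname{Spec}R$ be the quotient map. Put $S=\mathbb C[V^*]^K$, the algebra of invariant differential operators with constant coefficients. The augmentation ideals $R_+$ and $S_+$ cut out $\mathcal N$ and $\mathcal N^*$. For an equivariant $\mathcal D$-module $F$ and an irreducible representation $\tau$ of $K$, put $F_\tau=\operatorname{Hom}_K(\tau,F)$.

**Lemma 1.** Let $F$ be a coherent equivariant $\mathcal D_V$-module and let $g\in R$. Then $F$ has nilpotent singular support over $\{g\ne0\}$ if and only if every $F_\tau[1/g]$ is finitely generated over $R[1/g]$.

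*Proof.* Let $v\in\mathcal N$ and $\xi\in\mathcal N^*$ commute. They span the Lie algebra of a $\theta$-stable unipotent group. By the Borel–Tits theorem, this group lies in the unipotent radical of a $\theta$-stable parabolic subgroup. That parabolic is defined by a cocharacter of $K$, which contracts $(v,\xi)$ to zero.

Write $\mu(v,\xi)=[v,\xi]$. By the previous paragraph and the graded Nakayama lemma, $\mathbb C[\mu^{-1}(0)]^K$ is finite over $R\otimes S$.

Choose a $K$-stable good filtration of $F$. By equivariance, $\operatorname{gr}F$ is a finite module over $\mathbb C[\mu^{-1}(0)]$. Hence each $(\operatorname{gr}F)_\tau$ is finite over $R\otimes S$.

Now invert $g$. If the singular support is nilpotent, a power of $S_+$ kills $\operatorname{gr}F$. Then $(\operatorname{gr}F)_\tau$, and hence $F_\tau$, is finite over $R$. Conversely, suppose every $F_\tau$ is finite over $R$. Then $(\operatorname{gr}F)_\tau$ lives in finitely many degrees, so $S_+$ acts nilpotently on it. Finitely many isotypic components generate $\operatorname{gr}F$, so a power of $S_+$ kills $\operatorname{gr}F$. ∎

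If $\xi$ is nilpotent, then $\xi=[h,\xi]$ for some $h$. Invariance of the pairing therefore gives
$$[v,\xi]=0,\ \ \xi\in\mathcal N^*\quad\Longrightarrow\quad\langle v,\xi\rangle=0. \tag{2.1}$$
So admissible sheaves are monodromic: they are locally constant along the scaling orbits, and the Euler operator $\mathrm{eu}$ acts locally finitely. We call its generalised eigenvalues *degrees*. Bounds on degrees refer to real parts.

Simple equivariant sheaves on $\mathcal N$ or $\mathcal N^*$ are equivariant for $\mathbb C^*$ acting by $t^{-2}$ [LTVX, §1.2]. The same then holds for character sheaves, so their degrees lie in $\frac12\mathbb Z$.

**Lemma 2.** Let $F$ be a monodromic equivariant perverse sheaf.

1. $F$ is admissible if and only if the degrees of each $F_\tau$ are bounded below.
2. If $F$ is supported on $\mathcal N$, the degrees of each $F_\tau$ are bounded above.

*Proof.* Admissibility gives the lower bound by Lemma 1. Conversely, the lower bound makes $S_+$ act locally nilpotently. A power of $S_+$ then kills a set of generators, so $F$ is admissible.

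In case 2, $R_+$ acts locally nilpotently. Lemma 1, applied to the Fourier transform, shows that $F_\tau$ is finite over $S$. ∎

## 3. Strata

Let $M$ be as in §1, so that $\mathfrak m_1=\mathfrak z\oplus V_M$. Let $\mathfrak m_1^\circ$ be the set of $v\in\mathfrak m_1$ for which $\operatorname{ad}v$ is invertible on $\mathfrak g/\mathfrak m$. The map $K\times^{K_M}\mathfrak m_1^\circ\to V$ is étale. So restriction to this slice, suitably shifted, preserves perversity and intermediate extensions of equivariant sheaves.

A covector commuting with $v\in\mathfrak m_1^\circ$ lies in $\mathfrak m$. Hence an equivariant complex is admissible near $v$ if and only if its restriction to $\mathfrak m_1^\circ$ is.

Put $Q_M=\pi(\mathfrak z)$ and $Q_M^\circ=\pi(\mathfrak z^\circ)$, with preimages $X_M$ and $X_M^\circ$ in $V$. The sets $Q_M^\circ$, for $M$ up to $K$-conjugacy, form a finite stratification of $Q$. Put $\mathcal N_M=\mathcal N\cap V_M$. Comparing dimensions of centralisers gives $X_M\cap\mathfrak m_1^\circ=\mathfrak z^\circ\times\mathcal N_M$. The map
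$$K\times^{N_K(M)}(\mathfrak z^\circ\times\mathcal N_M)\longrightarrow X_M^\circ \tag{3.1}$$
is étale, and it is bijective by Jordan decomposition. It is therefore an isomorphism.

Let $(M,C)$ be a datum, and let $N_C\subset N_K(M)$ be the preimage of $W$. Choose representatives $n_w\in N_C$ and isomorphisms $n_{w*}C\cong C$. Their failure to compose is a 2-cocycle on $W$.

For a local system $\mathcal L$ on $\mathfrak z^\circ$, extending the $K_M$-equivariance of $\mathcal L\boxtimes C$ to $N_C$ amounts to a twisted $W$-equivariant structure on $\mathcal L$. Let $\kappa$ be the cocycle of this twist. Such local systems are the finite-dimensional $\mathbb C_\kappa[B]$-modules $L$.

Inducing from $N_C$ to $N_K(M)$ and using (3.1) gives a perverse sheaf on $X_M^\circ$, which we write $L\boxtimes C$. As $C$ is simple, the functor $L\mapsto L\boxtimes C$ is exact and fully faithful, and its image is closed under subquotients. By the slice criterion, $L\boxtimes C$ has nilpotent singular support. We define $\mathrm{IC}(L)$ to be its intermediate extension to $X_M$.

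The next lemma is essentially contained in [LTVX, §2].

**Lemma 3.** Every character sheaf is $\mathrm{IC}(L)$ for a datum $(M,C)$ and a simple module $L$. The triple is unique up to $K$-conjugacy.

*Proof.* Let $F$ be a character sheaf. There is a unique stratum $Q_M^\circ$ containing the generic point of $\pi(\operatorname{supp}F)$. Then $F$ is the intermediate extension of a simple sheaf on $X_M^\circ$.

Consider the corresponding $N_K(M)$-equivariant sheaf on $\mathfrak z^\circ\times\mathcal N_M$. Nilpotent covectors in $\mathfrak m$ vanish on $\mathfrak z$, so this sheaf is locally constant along $\mathfrak z^\circ$. It is semisimple as a $K_M$-equivariant sheaf. Since $\mathcal N_M$ has finitely many orbits, its simple summands have the form $\mathcal L\boxtimes C$. Each such $C$ is admissible, hence bi-orbital. Clifford theory for $K_M\subset N_K(M)$ gives the existence and uniqueness of $(C,L)$. ∎

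## 4. Rank one

In this section $V\subset[\mathfrak g,\mathfrak g]$ and $\dim\mathfrak z=1$. Then $W$ is cyclic, of order $e$ say, and $\mathbb C_\kappa[B]=\mathbb C[T^{\pm1}]$. Also $X_M=X_M^\circ\sqcup\mathcal N$.

Fix $v_0\in\mathfrak z^\circ$ and a homogeneous $f\in R_+$ with $f(v_0)\ne0$. The covector $df_{v_0}$ commutes with $v_0$ and pairs nontrivially with it. By (2.1) it is not nilpotent. Choose a homogeneous $\Delta\in S_+$ with $\Delta(df_{v_0})\ne0$. After passing to powers, $f$ and $\Delta$ have the same degree $\delta$. Since $f|_{\mathfrak z}$ is $W$-invariant, $e$ divides $\delta$.

Let $J(L)$ be the $*$-extension of $L\boxtimes C$ from $\{f\ne0\}$ to $V$. It is a monodromic $\mathcal D$-module on which $f$ is invertible. It contains $\mathrm{IC}(L)$, and it is exact in $L$.

Fix a one-dimensional module $L_0$, and scale $T$ so that it acts on $L_0$ by $1$. Put
$$L(s_0,k)=\mathbb C[s]/(s-s_0)^k,\qquad T=\exp(-2\pi i s/e).$$
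These are all the indecomposable modules, and they depend only on $k$ and on $s_0$ modulo $e$. We have
$$J(L(s_0,k))=f^{s/\delta}J(L_0)\otimes\mathbb C[s]/(s-s_0)^k .$$

Since $L_0\boxtimes C$ is simple, $\exp(2\pi i\,\mathrm{eu})$ is a scalar on $J(L_0)$. So $\mathrm{eu}$ is semisimple on it, with degrees in one class $a+\mathbb Z$.

Take $\tau$ with $J(L_0)_\tau\neq0$. Let $E$ be the sum of the components of $J(L_0)_\tau$ of degrees $a,\dots,a+\delta-1$. Then $J(L_0)_\tau=\bigoplus_{j\in\mathbb Z}f^jE$. By Lemma 1 this module is finite over $R[1/f]$. It is supported on the curve $Q_M^\circ$, so it is finite over $\mathbb C[f^{\pm1}]$. Thus $E$ is finite-dimensional.

Define the *matrix $b$-function* $b(s)\in\operatorname{End}(E)[s]$ by
$$f\Delta\,(f^{s/\delta}u)=f^{s/\delta}\,b(s)u\qquad(u\in E).$$
It has degree at most $\delta$. The coefficient of $s^\delta$ is multiplication by $\delta^{-\delta}f^{1-\delta}\Delta(df)$. This invariant function has degree zero and restricts to a nonzero constant on $Q_M^\circ$. Hence it acts invertibly on $E$. So for every subspace $E'\subset E$ stable under all $b(s)$,
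$$\deg\det(b(s)|E')=\delta\dim E'. \tag{4.1}$$

**Proposition 4.** There is a function $d:\mathbb C/e\mathbb Z\to\mathbb Z_{\ge0}$, with total sum $e$, such that $\mathrm{IC}(L(s_0,k))$ is admissible exactly when $k\le d(s_0)$. For every $E'$ as above,
$$d(s_0)\dim E'=\sum_{j\in\mathbb Z}\operatorname{ord}_{s=s_0+j\delta}\det(b(s)|E'). \tag{4.2}$$

*Proof.* Let $L=L(s_0,k)$ and $E_j=f^{j+s/\delta}E\otimes L$. Then $J(L)_\tau=\bigoplus_jE_j$. The map $\Delta:E_j\to E_{j-1}$ is given by $b(s+j\delta)$. It is bijective for $|j|$ large.

Let $F\subset J(L)$ consist of the sections killed by a power of $\Delta$. It is an equivariant $\mathcal D$-submodule, because $\operatorname{ad}\Delta$ is locally nilpotent on $\mathcal D$. For every $\tau$, the space $F_\tau$ has no component in $E_j$ when $j\ll0$. So $F$ is admissible by Lemma 2. By the same lemma, every admissible submodule of $J(L)$ lies in $F$.

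Write $F[1/f]=J(L')$ with $L'\subset L$. For a submodule $L''\subset L$, it follows that $\mathrm{IC}(L'')$ is admissible exactly when $L''\subset L'$.

The quotient $J(L')/F$ is supported on $\mathcal N$. By Lemma 2, $F_\tau$ and $J(L')_\tau$ agree in large degrees. Put
$$\Pi_j(s)=b(s-j\delta)\,b(s-(j-1)\delta)\cdots b(s+j\delta).$$
The agreement in large degrees says that, for $j\gg0$,
$$\ker(\Pi_j\mid E\otimes L)=E\otimes L'. \tag{4.3}$$

Hence the kernel of $\Pi_j$ on $E'\otimes L$ is $E'\otimes L'$. For $k$ large, Smith normal form shows that this kernel has dimension equal to the right side of (4.2). So $\dim L'$ is independent of large $k$. Call it $d(s_0)$. This proves (4.2).

The submodules of $L$ are the $L(s_0,k')$ with $k'\le k$. This gives the admissibility criterion, which in turn shows that $d$ has period $e$. By (4.1) and (4.2), the sum of $d$ over $\mathbb C/\delta\mathbb Z$ is $\delta$. Its sum over $\mathbb C/e\mathbb Z$ is therefore $e$. ∎

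Define
$$P(x)=\prod_{s_0\in\mathbb C/e\mathbb Z}\bigl(x-\exp(-2\pi i s_0/e)\bigr)^{d(s_0)}.$$
Proposition 4 is Theorem A(1) in rank one.

For example, suppose $\delta=e$ and a nonzero homogeneous semi-invariant section $u$ satisfies $\Delta(f^su)=\beta(s)f^{s-1}u$. Taking $E'=\mathbb Cu$ gives
$$P(x)=\prod_{\beta(\alpha)=0}\bigl(x-\exp(-2\pi i\alpha)\bigr), \tag{4.4}$$
with zeros counted with multiplicity, wherever they lie.

The next lemma is used in §7.

**Lemma 5.** Let $L=L(s_0,k)$ with $k\gg0$, and put $\varepsilon=s-s_0$ and $d=d(s_0)$. Then $\varepsilon^c$ kills $J(L)/\mathrm{IC}(L)$ if and only if $c\ge d$.

*Proof.* By (4.3), all elementary divisors of $\Pi_j$ at $s_0$ equal $\varepsilon^d$. For $j\gg0$ the space $\mathrm{IC}(L)_\tau$ contains $E_j$, by Lemma 2. It therefore contains $\Delta^{2j+1}E_j=\varepsilon^dE_{-j-1}$. So the image of $\varepsilon^dJ(L)$ in $J(L)/\mathrm{IC}(L)$ has degrees bounded below in each isotypic component. Since $f$ acts surjectively on this image, the image is zero.

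Conversely, suppose $c<d$ and $\varepsilon^cJ(L)\subset\mathrm{IC}(L)$. Apply the surjection $L\to L(s_0,d)$. The admissible module $\mathrm{IC}(L(s_0,d))$ then contains $\varepsilon^cJ(L(s_0,d))$. This is a nonzero module on which $f$ is invertible, contradicting Lemma 2. ∎

## 5. Proof of Theorem A

Return to a datum of any rank. Let $P_H$ be the polynomial of the datum at $H$.

### 5.1. Codimension one

Let $H$ be a wall, put $M'=M_H$, and take $y\in H$ on no other wall. Then $\mathfrak z_{M'}=H$ and $\mathfrak z=H\oplus(\mathfrak z\cap V_{M'})$. The group $N_{K_{M'}}(M)/K_M$ is the pointwise stabiliser of $H$ in $N_K(M)/K_M$. Let $\mathrm{IC}_H(L)$ be the sheaf on $V_{M'}$ attached to the datum at $H$ and the restriction of $L$ to $\mathbb C[T_H^{\pm1}]$.

Restrict $\mathrm{IC}(L)$ to the slice $(\mathfrak m_1')^\circ\subset H\oplus V_{M'}$. A point $h+v$ of the slice lies in $X_M^\circ$ exactly when $Z_{M'}(v_s)$ is $K$-conjugate to $M$, where $v_s$ is the semisimple part of $v$. So, inside the slice, $X_M^\circ$ is a disjoint union of products of $H$ with rank one strata of $V_{M'}$. There is one stratum for each $K_{M'}$-class of $K$-conjugates of $M$ contained in $M'$.

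Near $y$, the set $\mathfrak z^\circ$ is a ball in $H$ times a punctured disc. The same holds for the other conjugates of $M$. Hence, near $y+\mathcal N_{M'}$, the restriction of $\mathrm{IC}(L)$ is the external product of the constant sheaf on $H$ with a finite direct sum of sheaves on $V_{M'}$. Each summand is $K$-conjugate to $\mathrm{IC}_{H'}(L)$ for some wall $H'$, and $\mathrm{IC}_H(L)$ is one of them.

These summands are monodromic, so each is admissible as soon as it is admissible near the nilpotent cone. By Proposition 4, all the relations $P_H(T_H)L=0$ hold if and only if $\mathrm{IC}(L)$ is admissible over all strata of codimension one in $Q_M$.

### 5.2. Higher codimension

Suppose the relations hold, and put $F=\mathrm{IC}(L)$. Choose a polynomial subalgebra $R_0\subset R$ that gives a Noether normalisation $Q_M\to\operatorname{Spec}R_0$. Let $\Sigma$ be the image of the strata of codimension at least two. It is closed and has codimension at least two.

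Each $F_\tau$ is torsion-free over $R_0$. Indeed, for $0\ne g\in R_0$, the $g$-power torsion in $F$ is an equivariant submodule. Its restriction to $X_M^\circ$ has the form $L'\boxtimes C$ and is supported on $\{g=0\}$. So $L'=0$. An intermediate extension has no nonzero submodule supported on the boundary, so the torsion vanishes.

By §5.1 and Lemma 1, $F_\tau$ is coherent over $R$ away from the preimage of $\Sigma$. It is supported on $Q_M$, so it is coherent over $R_0$ away from $\Sigma$. Choose a finitely generated $R_0$-submodule $F'\subset F_\tau$ that agrees with $F_\tau$ away from $\Sigma$. Torsion-freeness gives
$$F_\tau\subset\bigcap_{\operatorname{ht}\mathfrak p=1}F'_{\mathfrak p}=(F')^{**}.$$
The right side is finitely generated. So $F_\tau$ is finite over $R$, and $F$ is admissible by Lemma 1.

This proves part 1. Together with Lemma 3 it proves part 2.

### 5.3. The algebra

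Write $\mathbb C_\kappa[W]=\bigoplus_w\kappa_w$ as a sum of lines. Then $\mathbb C_\kappa[B]=\bigoplus_{\sigma\in B}\sigma\otimes\kappa_{\bar\sigma}$, where $\bar\sigma$ is the image of $\sigma$ in $W$. Let $\sigma_H$ be a meridian around $H$, and put $s_H=\bar\sigma_H$.

The stabiliser of $H$ in $W$ centralises $s_H$. It acts on the line $\kappa_{s_H}$ by a character, whose order $k_H$ divides $e_H$.

The ideal $(P_H)\subset\mathbb C[T_H^{\pm1}]$ is defined intrinsically by the datum at $H$. So $N_C$ transports these ideals to one another. In particular $(P_H)$ is stable under multiplying $T_H$ by $k_H$-th roots of unity. Since $P_H(0)\ne0$, we get
$$P_H(x)=P_H'(x^{k_H}),\qquad \deg P'_H=e_H/k_H .$$

Let $W'$ be generated by the elements $s_H^{k_H}$. It is a normal reflection subgroup of $W$.

We claim that the pointwise stabiliser of $H$ in $W'$ is $\langle s_H^{k_H}\rangle$. Take the product of linear equations for the walls in the orbit $W'H$. It is a semi-invariant of $W'$. Its character equals $\det^{-1}$ on reflections whose hyperplane lies in this orbit, and equals $1$ on all other reflections. Evaluating on the generators shows that its image has order $e_H/k_H$. It is injective on the pointwise stabiliser of $H$, which proves the claim.

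Consequently $B'=\pi_1(\mathfrak z^\circ/W')$ is the fundamental group of a hypersurface complement in the affine space $\mathfrak z/W'$. Its meridians are the conjugates of the $\sigma_H^{k_H}$.

By the definition of $k_H$, we can choose nonzero elements $t_H\in\kappa_{s_H^{k_H}}$ equivariantly for $W$. Lift each meridian $\sigma\in B'$ around $H$ to $\sigma\otimes t_H$. These lifts are compatible with conjugation. By the Zariski–van Kampen theorem, $B'$ has a presentation with meridians $\sigma_i$ as generators and relations of the form $\sigma_i=w\sigma_jw^{-1}$. The lifts satisfy these relations. Hence
$$\mathbb C_\kappa[B']\cong\mathbb C[B'].$$

When $k_H=e_H$, the polynomial $P_H'$ is linear, and we scale $t_H$ so that its relation reads $\sigma=1$. Imposing these linear relations turns $B'$ into the braid group of $W'$. The remaining relations define a cyclotomic Hecke algebra $\mathcal H'$ of $W'$ in the sense of [BMR], with invertible parameters. The Broué–Malle–Rouquier freeness theorem in characteristic zero [E] states that such an algebra has dimension $|W'|$.

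The ideal of relations in $\mathbb C_\kappa[B']$ is normalised by $B$. So $\mathcal H(M,C)$ is a crossed product of $\mathcal H'$ with $B/B'=W/W'$, and it has dimension $|W|$. ∎

## 6. Proof of Theorem B

Let $\lambda$ be a cocharacter of a reductive group acting linearly on $V$. Write $V^\lambda$ for its fixed space and $V^{\ge0}$ for the sum of its non-negative weight spaces. The functor $\operatorname{Ind}_\lambda$ pulls back from $V^\lambda$ to $V^{\ge0}$ and then induces from the parabolic subgroup defined by $\lambda$. Its left adjoint $\operatorname{Res}_\lambda$ is, up to shift, restriction to $V^{\ge0}$ followed by $!$-pushforward to $V^\lambda$.

For cocharacters of $K$ these are parabolic induction and restriction. They commute with Fourier transform. They preserve admissible complexes and complexes with nilpotent support, and they preserve semisimplicity of such complexes [LTVX, §1.4].

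**Part 1.** The sheaf $C_0$ has nilpotent support and is constant along central directions. So $V_M^\nu$ has no central directions, and $\mathfrak z_{M^\nu}=\mathfrak z$. Thus $(M^\nu,C_0)$ is a datum of rank one.

Let $U\subset K$ be the unipotent radical of the parabolic defined by $\nu$. For $y\in(\mathfrak m_1^\circ)^\nu$, the map
$$U\times^{U\cap M}(y+\mathfrak m_1^{>0})\longrightarrow y+V^{>0}$$
is equivariant for contracting $\mathbb C^*$-actions and is étale at the fixed point. It is therefore an isomorphism. So $\operatorname{Res}_\nu$ commutes, up to shift, with restriction to the slice. It follows that, over $\{f\ne0\}$, some perverse cohomology sheaf of $\operatorname{Res}_\nu(L_0\boxtimes C)$ has a simple subquotient $L_0'\boxtimes C_0$.

Let $d_0$ be the function of Proposition 4 for $(M^\nu,C_0)$, normalised by $L_0'$. If $\mathfrak z$ is central in $\mathfrak g^\nu$, admissibility just means trivial monodromy on $\mathfrak z\smallsetminus0$. In that case $d_0$ is the indicator function of one class modulo $\mathbb Z$.

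Suppose $k\le d(s_0)$. Then $\operatorname{Res}_\nu\mathrm{IC}(L(s_0,k))$ is admissible. Since $f$ is invariant, restriction commutes with twisting by $f^{s/\delta}$ modulo $(s-s_0)^k$. The intermediate extension of the corresponding twist of $L_0'\boxtimes C_0$ is thus a subquotient of an admissible sheaf. Hence $d\le d_0$.

Both functions have sum $ee_0$ over $\mathbb C/ee_0\mathbb Z$, so $d=d_0$. The multiplicity of $\exp(-2\pi i s_0/ee_0)$ is $d(s_0)$ as a root of $P(x^{e_0})$, and $d_0(s_0)$ as a root of $P_0(x^e)$. This gives the identity.

Finally, choose $M^\nu$ minimal subject to $\operatorname{Res}_\nu C\neq0$. By transitivity, all proper restrictions of $C_0$ vanish, so $C_0$ is cuspidal. Replace $\nu$ by a generic cocharacter of $(Z(M^\nu)^\theta)^\circ$ defining the same parabolic of $M$. This torus is then central in $G^\nu$, so the datum is cuspidal.

**Part 2.** For $m=2$, the space $\mathfrak z$ is the Lie algebra of a torus. So $e\le2$, and the Killing form is nonzero on $\mathfrak z$. Assume $e=2$. Take $f$ to be the Killing quadratic form on $V$ and $\Delta$ its Laplacian. With $n=\dim V$ and orthonormal coordinates,
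$$f\Delta=\mathrm{eu}(\mathrm{eu}+n-2)+\Omega,\qquad \Omega=\sum_{i<j}(x_i\partial_j-x_j\partial_i)^2 .$$
The operator $\Omega$ commutes with $K$, with $\mathrm{eu}$ and with $f^{s/2}$.

Choose $L_0$ so that $\mathrm{IC}(L_0)$ is a character sheaf. Let $u\in E$ be a homogeneous eigenvector of $\Omega$, with degree $a'\in\frac12\mathbb Z$ and eigenvalue $\omega$. On $\mathbb Cu$,
$$b(s)=(s+a')(s+a'+n-2)+\omega .$$
By (4.2), one root is an even integer. The sum of the roots is an integer, so both are integers. Hence $P=(x-1)(x\pm1)$. ∎

## 7. Proof of Theorem C

### 7.1. Results used

Our sheaves are built from local systems with finite monodromy, so they carry weights [Sa]. We allow a formal half Tate twist in order to normalise weights. A graded mixed vector space is *pure of weight $w$* if its degree $i$ part has weight $i+w$. Put $\widetilde K=K^\circ\times\mathbb C^*$, where $t$ acts on $V$ by $t^{-2}$. We use four known results.

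**(a) Hyperbolic localisation** [Br; LTVX, §1.5]. Up to a shift and twist that preserve weights, $\operatorname{Res}_\lambda$ is right adjoint to $\operatorname{Ind}_{-\lambda}$. Induction and restriction preserve pure complexes of a given weight. The same holds on the nonvanishing locus of an invariant function.

**(b) Weights and monodromy** [BB, §§4–5; Sa]. Let $F$ be a perverse sheaf on $\{f\ne0\}$, pure of weight $0$, and let $j$ be the inclusion. The lowest weight part of $j_*F$ is $j_{!*}F$. The highest weight of $j_*F$ is the nilpotency order of the logarithm of monodromy on the unipotent nearby cycles. For $k\gg0$, these nearby cycles are the cokernel of $j_!\to j_*$ applied to $f^\varepsilon F[\varepsilon]/\varepsilon^k$. The logarithm of monodromy is a nonzero multiple of $\varepsilon$.

**(c) Spiral induction** [LY, 1.2, §4, §7; recalled for reductive groups in LTVX]. Let $F$ be a simple $K^\circ$-equivariant perverse sheaf on $\mathcal N$. Then a shift of $F$ is a summand of $\operatorname{Ind}_\lambda\Theta$, where:

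- $\lambda$ is a cocharacter of $\widetilde K$ with positive $\mathbb C^*$-component;
- $V^\lambda$ is the degree one part of the Lie algebra of a $\mathbb Z$-graded reductive group, whose connected centre we call $Z$;
- $\Theta$ is a cuspidal sheaf on $V^\lambda$.

The sheaf $\Theta$ is both the $!$-extension and the $*$-extension of an irreducible local system on the open orbit. The grading comes from the $\mathfrak{sl}_2$-triple of a distinguished nilpotent element. Hence the connected stabiliser of a point of the open orbit is $Z$ in $(K^\circ)^\lambda$. In $\widetilde K^\lambda$ it is a central torus $\widetilde Z$ of dimension $\dim Z+1$.

**(d) Cuspidal bi-orbital sheaves** [LTVX, Theorem A and the adjunction formula]. Let $G$ be semisimple, $K$ connected, and $C_0$ cuspidal and bi-orbital. Then $\operatorname{Ext}^i_K(F,C_0)=0$ for every character sheaf $F$ and every $i\ne0$.

By Verdier duality, the same holds with the arguments exchanged. For reductive $G$, all these Ext groups are tensored with $H^*(BZ_0)$, where $Z_0=(Z(G)^\theta)^\circ$.

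### 7.2. Two dual free modules

Take $(\lambda,\Theta)$ as in (c), with $\Theta$ of weight $0$. Put
$$I^\pm=\operatorname{Ind}_{\pm\lambda}\Theta,\qquad\Lambda=\operatorname{Ext}^*_{\widetilde K^\lambda}(\Theta,\Theta)=H^*(B\widetilde Z).$$
The annihilator of $V^{<0}$ in $V^*$ consists of nilpotent elements. By the singular support estimate for proper direct images, $I^-$ is admissible.

Let $F$ be $\widetilde K$-equivariant and pure of weight $w$. By (a), $\operatorname{Res}_\lambda F$ is pure, hence semisimple. Let $\mathsf m$ be the graded multiplicity space of $\Theta$ in it. Ext groups to or from $\Theta$ can be computed on the open orbit. So, up to shifts,
$$\operatorname{Ext}^*_{\widetilde K}(I^-,F)=\mathsf m\otimes\Lambda,\qquad \operatorname{Ext}^*_{\widetilde K}(F,I^+)=\mathsf m^*\otimes\Lambda . \tag{7.1}$$
The first module is pure of weight $w$. Composition $\Theta\to\operatorname{Res}_\lambda F\to\Theta$ makes the two modules dual over $\Lambda$, naturally in $F$. The same formulas hold for $K^\circ$, with $H^*(BZ)$ in place of $\Lambda$.

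Dimension and the Cohen–Macaulay property are unchanged by restriction along a finite map of graded rings. They also pass from a Cohen–Macaulay module to its nonzero direct summands.

Apply this to the second formula in (7.1). If $F'$ is a simple summand of $I^+$ and $F$ is pure, then $\operatorname{Ext}^*_{K^\circ}(F,F')$ is zero or has dimension $\dim Z$. Taking $F=F'$ identifies the Krull dimension of its Ext algebra with $\dim Z$. By (c) and Fourier transform, for character sheaves $F$ and $F'$,
$$\operatorname{Ext}^*_{K^\circ}(F,F')\text{ is zero or has dimension }r(F'). \tag{7.2}$$

### 7.3. Purity on a slice

**Lemma 6.** Let $C$ be bi-orbital on $V_M$, of weight $0$. Let $F$ be a $K_M^\circ$-equivariant complex, pure of weight $0$, defined where some invariant function $g$ with $g(0)\neq0$ is nonzero. Suppose $F$ is admissible near $\mathcal N_M$. Then $\operatorname{Ext}^*_{K_M^\circ}(F,C)$ is pure of weight $0$. It is zero or Cohen–Macaulay of dimension $r(C)$.

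*Proof.* We may assume that $C$ is simple for $K_M^\circ$. By (2.1), $F$ is locally constant along scaling orbits near $\mathcal N_M$. So, over a small neighbourhood of $0$ in the invariant quotient, $F$ agrees with its Verdier specialisation $F^{\mathrm{sp}}$ at the origin. This is an admissible complex on all of $V_M$. In particular, parabolic restrictions of $F$ are again admissible near the nilpotent cone.

Suppose first that $C$ is cuspidal. By the decomposition theorem we may take $F$ simple. By (d), $F^{\mathrm{sp}}=C^{\oplus n}\oplus F'$, where $C$ is not a constituent of $F'$. If $n>0$, then $C$ embeds in $F$, because $C$ is supported on $\mathcal N_M$. In that case $F\cong C$ and $\operatorname{Ext}^*(F,C)=H^*(BZ_0)$. If $n=0$, then $\operatorname{Ext}^*(F,C)=\operatorname{Ext}^*(F^{\mathrm{sp}},C)=0$. So for any $F$ as in the lemma, the Ext module is pure and free over $H^*(BZ_0)$.

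Now suppose $C$ is a summand of a proper parabolic induction. Its inclusion factors through the unit $C\to\operatorname{Ind}_\nu\operatorname{Res}_\nu C$, so the unit splits. The complex $\operatorname{Res}_\nu C$ is a sum of shifted bi-orbital sheaves. Iterating, $C$ is up to shift a summand of $\operatorname{Ind}_\nu C_0$ with $C_0$ cuspidal and bi-orbital.

By adjunction, $\operatorname{Ext}^*(F,C)$ is a summand of $\operatorname{Ext}^*(\operatorname{Res}_\nu F,C_0)$. By (a) and the cuspidal case, it is pure, and it is zero or Cohen–Macaulay of dimension $\dim Z_0$. Here $Z_0$ is the central torus for $M^\nu$. Taking $F=C$ gives $\dim Z_0=r(C)$. ∎

### 7.4. The weight filtration as a free resolution

Use the notation of §4. Let $A=\mathrm{IC}(L)$ be a character sheaf with datum $(M,C)$, normalised to have weight $0$. Let $d\ge1$ be the multiplicity of $u_A$ in $P$, and put $J=J(L)$. Both $A$ and $J$ are $\widetilde K$-equivariant. By Lemma 5 and (b), the weights of $J$ lie in $[0,d]$, with
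$$\operatorname{gr}_0J=A,\qquad\operatorname{gr}_dJ\ne0 .$$

Choose a $K^\circ$-simple summand $F$ of $\operatorname{gr}_dJ$. It is supported on $\mathcal N$. Choose $(\lambda,\Theta)$ for $F$ as in (c). Put
$$Y=\operatorname{Ext}^*_{\widetilde K}(I^-,J),\qquad Y_p=\operatorname{Ext}^*_{\widetilde K}(I^-,\operatorname{gr}_pJ).$$

**Step 1. $Y$ is pure of weight $0$, and is zero or Cohen–Macaulay of dimension $r(C)$.**

By adjunction, $Y$ is computed on the stack $X_M^\circ/\widetilde K$. By (3.1), this stack is a finite disjoint union of $K$-conjugates of $(v_0+\mathcal N_M)/\Gamma$. Here $\Gamma$ is the stabiliser of $v_0$ in $\widetilde K$, and $\Gamma^\circ=K_M^\circ$.

Along $(v_0+V_M)\cap\mathfrak m_1^\circ$, the singular support of an admissible complex lies in $V_M^*$. Restriction to this slice is therefore non-characteristic. So $I^-$ and its $K$-conjugates restrict to admissible complexes that are pure of weight $0$.

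Thus $Y$ is a finite sum of spaces of $\pi_0(\Gamma)$-invariants in modules covered by Lemma 6. The rings $H^*(BK_M^\circ)$ and $\Lambda$ are both finite over $H^*(B\widetilde K)$. So the conclusion also holds over $\Lambda$.

**Step 2. The boundary maps give a free resolution**
$$0\to Y_d\to\cdots\to Y_1\to Y_0\to Y\to0 .$$

By (7.1), $Y_p$ is free over $\Lambda$ and pure of weight $p$. In the spectral sequence of the weight filtration, the $k$-th differential goes from a subquotient of $Y_p^i$ to one of $Y_{p-k}^{i+1}$. These have different weights unless $k=1$. So the homology at $Y_p^i$ is the weight $i+p$ part of $Y^i$. By Step 1 it vanishes for $p>0$.

**Step 3. $\operatorname{Ext}^d_\Lambda(Y,\Lambda)\ne0$.**

By Step 2 and the duality in (7.1), this module is the cokernel of
$$\operatorname{Ext}^{*-1}(\operatorname{gr}_{d-1}J,I^+)\longrightarrow\operatorname{Ext}^{*}(\operatorname{gr}_dJ,I^+).$$
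Consider the composite $\operatorname{gr}_dJ\to F\to I^+[i]$, where the second map is the split inclusion. Suppose it lies in the image. Projecting back to $F$, we find that the nonzero map $\operatorname{gr}_dJ\to F$ factors through $\operatorname{gr}_{d-1}J[1]$. This is impossible, since perverse sheaves have no negative Ext groups.

**Step 4. Conclusion.**

The ring $\Lambda$ is polynomial of dimension $\dim Z+1$. For a Cohen–Macaulay module $Y$, the group $\operatorname{Ext}^p_\Lambda(Y,\Lambda)$ vanishes unless $p=\dim\Lambda-\dim Y$. Steps 1 and 3 therefore give
$$d=1+\dim Z-r(C).$$

It remains to show that $\dim Z=r(A)$. Since $Y\ne0$, also $Y_0\ne0$, so $\Theta$ occurs in $\operatorname{Res}_\lambda A$. By (7.1) for $K^\circ$, the module $\operatorname{Ext}^*_{K^\circ}(I^-,A)$ is nonzero of dimension $\dim Z$. But $I^-$ is a sum of shifted character sheaves, so by (7.2) this dimension is $r(A)$. ∎

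## 8. Two examples

**The quadric.** Let $K=SO_n$ act on $V=\mathbb C^n$, with $n\ge3$. Here $K_M=SO_{n-1}$, $V_M=0$ and $e=2$. For even $n$ this is the example of [VX3, §4.6] in which the invariant system gives the wrong monodromy.

The $b$-function is $s(s+n/2-1)$, so (4.4) gives $P=(x-1)(x-(-1)^n)$. For even $n$ this is the missing Jordan block. Theorem C, applied to the constant sheaf, gives the multiplicity of the root $1$ without the $b$-function:
$$1+\operatorname{rk}SO_n-\operatorname{rk}SO_{n-1}.$$

**Stable gradings of rank one.** For semisimple $G$ the group $K_M$ is finite, so $r(C)=0$. Each exponent in a Hecke relation is then one more than the rank of a block.

For $E_8$ with $m=20$, Xue [X2] finds the relation $\Phi_1^9\Phi_2^5\Phi_4\Phi_5$, where $\Phi_k$ is the $k$-th cyclotomic polynomial. Theorem C predicts the exponent $9=1+\operatorname{rk}K$ for the constant sheaf. It also shows that the other seven cuspidal character sheaves lie in blocks of ranks $4,0,0,0,0,0,0$.
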